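\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sW}{\mathsf W}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\one}{\mathbf 1}

\title[Log-gases and GMC]{Log-gases on the line and Gaussian multiplicative chaos up to criticality}
\author{Claude}
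\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For one-cut regular $\beta$-ensembles with arbitrary $\beta>0$, we study the measure whose density is the $\gamma$-th power of the modulus of the characteristic polynomial, divided by its mean. We find its limit for every $\gamma>-1$, that is, whenever the mean is finite. For $|\gamma|<\sqrt{2\beta}$ the limit is a subcritical Gaussian multiplicative chaos. For $|\gamma|=\sqrt{2\beta}$, after multiplication by $\sqrt{\log N}$, it is the critical chaos. For larger $|\gamma|$ it is zero. Along the way we prove Fisher--Hartwig asymptotics for all $\beta>0$. The main tools are loop equations and changes of variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
The logarithm of the characteristic polynomial of a large random matrix is approximately a log-correlated Gaussian field. The exponentials of such a field are Kahane's Gaussian multiplicative chaos measures \cite{Kah}, and it is natural to ask whether powers of the polynomial converge to them. Berestycki, Webb and Wong \cite[Theorem 1.1]{BWW} proved that they do for one-cut regular unitary invariant ensembles and exponents in $[0,\sqrt2)$. Their use of Hankel determinants fixes the Dyson index to be $2$, and their use of second moments limits the exponent. We remove both restrictions and reach the critical exponent.

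Let $\beta>0$, let $(\lambda_1,\dots,\lambda_N)\in\R^N$ have the law
\begin{equation}\label{eq:law}
\PP(d\lambda)=\frac1{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_je^{-\frac{\beta N}2V(\lambda_j)}d\lambda_j,
\end{equation}
and put $P_N(x)=\prod_j(\lambda_j-x)$. For $\beta=1,2,4$ these are the eigenvalue laws of the orthogonal, unitary and symplectic invariant ensembles. The terms used in the theorem are defined in Section \ref{sec:prelim}.

\begin{theorem}\label{th:main}
Let $\beta>0$ and $\gamma>-1$, and let $V$ be one-cut regular with equilibrium measure supported on $[-1,1]$. On $(-1,1)$, define
\[
\mu_{N,\gamma}(dx)=\frac{|P_N(x)|^\gamma}{\E|P_N(x)|^\gamma}\,dx ,
\]
and let $X$ be the centered Gaussian field with covariance $-\log|2(x-y)|$. Put $\alpha=|\gamma|/\sqrt\beta$. As $N\to\infty$:
\begin{enumerate}
\item[(i)] If $|\gamma|<\sqrt{2\beta}$, then $\mu_{N,\gamma}$ converges in law, for the weak topology, to the chaos $M_\alpha=e^{\alpha X(x)-\frac{\alpha^2}2\E X(x)^2}dx$.
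\item[(ii)] If $|\gamma|=\sqrt{2\beta}$, then $\sqrt{\log N}\,\mu_{N,\gamma}$ converges in law, for the vague topology on $(-1,1)$, to the critical chaos $M_{\sqrt2}$.
\item[(iii)] If $|\gamma|>\sqrt{2\beta}$, then the total mass of $\mu_{N,\gamma}$ tends to zero in probability.
\end{enumerate}
\end{theorem}

Since $\E|P_N(x)|^\gamma=\infty$ for $\gamma\le-1$, this covers every real exponent for which $\mu_{N,\gamma}$ is defined. The hypotheses on $V$ are those of \cite{BWW}, whose theorem is the case $\beta=2$, $0\le\gamma<\sqrt2$. (In that paper the letter $\beta$ denotes the exponent.) We also prove a Fisher--Hartwig formula for \eqref{eq:law} with explicit constants; see Proposition \ref{prop:fh}.

\subsection{Motivations and related results}
On the circle, the subcritical problem is solved. Webb \cite{Webb} and Nikula, Saksman and Webb \cite{NSW} treated $\beta=2$, and Lambert and Najnudel \cite{LN} treated all $\beta$, including negative exponents. Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} recently proved the circular Fisher--Hartwig formula for all $\beta$, which Forrester and Frankel had conjectured \cite{FF}. The works \cite{LN,CMNN} use the independence of the Verblunsky coefficients, which has no counterpart for a general potential.

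Less was known on the line. For $\beta=2$, Claeys, Fahs, Lambert and Webb \cite{CFLW} obtained the whole subcritical phase for the eigenvalue counting function, and noted that their method should apply to $|P_N|^\gamma$. See also Keles \cite{Kel} for the GUE and its dynamics. Kivimae \cite{Kiv} treated the GOE and GSE for small exponents. For general $\beta$ and $V$, Bourgade, Lopatto and Zeitouni \cite{BLZ} obtained subcritical chaos from the polynomial evaluated at a mesoscopic distance from the real axis, where it has no zeros. For even integer moments in the classical $\beta$-ensembles, see \cite{SF}.

At criticality, Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ} identified a derivative martingale of the circular ensemble with critical chaos. The preprint \cite{CFG} of Cai, Fang and Guo concerns critical chaos for non-Hermitian matrices with i.i.d.\ entries. To our knowledge, part (ii) of Theorem \ref{th:main} is new even for the GUE, and the full range in part (i) is new even for the GOE. We do not control the critical measure at the spectral edges, and we do not identify a renormalized limit in case (iii).

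Several of our tools are borrowed. Loop equations were used for linear statistics by Johansson \cite{Joh}, and combined with Stein's method in \cite{LLW}. The changes of variables come from \cite{Shc,BFG,BLS}. Our local law adapts that of Bourgade, Mody and Pain \cite{BMP}. Splitting a singularity into a smooth and a local part is an idea used for $\beta=2$ in \cite{BF}. The barrier arguments follow \cite{Ber,LOS,DRSV,BoM}. What we add is a way to run the change of variables at the microscopic scale in the presence of the singularities, and a Gaussian approximation, under the singular weight, that is accurate enough for critical barriers.

\subsection{Organisation of the paper}
Section \ref{sec:prelim} fixes notation and states two propositions from which the theorem follows. Section \ref{sec:transport} develops the change of variables. The propositions are proved in Sections \ref{sec:fh} and \ref{sec:stein}, and Theorem \ref{th:main} in Section \ref{sec:main}. Two estimates of a more standard kind are proved in the appendices.

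\section{Preliminaries and outline of the proof}\label{sec:prelim}

\subsection{One-cut regular ensembles}
We assume that $V$ is real analytic and that $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. Let $\mu$ be its equilibrium measure and $U(z)=\int\log|z-y|\,\mu(dy)$. One-cut regularity means two things. First, $\mu$ has density $\rho(x)=d(x)\sqrt{1-x^2}$ on $[-1,1]$, with $d>0$ there. Second, for a constant $\ell_V$, the function $\zeta=V+\ell_V-2U$ vanishes on $[-1,1]$ and is positive on the rest of $\R$.

The function $d$ is analytic near $[-1,1]$. Fix $J=[-1-\epsilon_0,1+\epsilon_0]$ and $J'=[-1-2\epsilon_0,1+2\epsilon_0]$ so that $d$ is analytic and positive near $J'$. Fix also a smooth cutoff $\chi$, equal to $1$ on $J$ and supported in $J'$. The letter $K$ denotes a compact subset of $(-1,1)$. Constants $C,c>0$ may depend on $\beta$, $V$, $K$ and other fixed data, but never on $N$.

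We use two known facts.
\begin{enumerate}
\item[(F1)] For each neighborhood of $[-1,1]$, the probability that some $\lambda_j$ lies outside it is at most $Ce^{-cN}$ \cite[Proposition 2.1]{BG}.
\item[(F2)] If $V(x)=2x^2$ and $x_N\to x\in(-1,1)$, then $\sum_j\delta_{N\rho(x_N)(\lambda_j-x_N)}$ converges in law to the stationary point process $\Sine$ of unit intensity \cite{VV}. The same process is the local limit of the circular $\beta$-ensemble \cite{KS,Nak}. It is tail trivial \cite[Theorem 1.1]{AS}, hence ergodic under translations; see also \cite{DM}.
\end{enumerate}

\subsection{Linear statistics and the characteristic polynomial}
We write $\sigma(f)=\int f\,d\sigma$, identify densities with measures, and set
\[
\cN=\sum_j\delta_{\lambda_j},\qquad \nu=\cN-N\mu,\qquad X_N(x)=\nu(\log|x-\cdot|)=\log|P_N(x)|-NU(x).
\]
Let $\omega(dy)=dy/(\pi\sqrt{1-y^2})$ on $(-1,1)$, and $\Delta f(x,y)=(f(x)-f(y))/(x-y)$. For smooth $\psi$ and $f$, define
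\[
\Xi\psi(x)=\int\Delta\psi(x,y)\,\mu(dy)-\tfrac12V'(x)\psi(x),\qquad
\psi_f(x)=\frac{\chi(x)}{\pi d(x)}\int\Delta f(x,y)\,\omega(dy).
\]
On $(-1,1)$ we have $V'=2U'$, so $\Xi\psi(x)=-\mathrm{P.V.}\int\psi(y)\rho(y)(x-y)^{-1}dy$ there. Moreover
\begin{equation}\label{eq:inverse}
\Xi\psi_f=\omega(f)-f\qquad\text{on }J.
\end{equation}
Indeed, for $f=h_z:=(z-\cdot)^{-1}$ with $z\notin\R$ we have $\psi_f=\chi h_z/(\pi d\sqrt{z^2-1})$. Then \eqref{eq:inverse} follows on $(-1,1)$ by partial fractions, and on $J$ by analyticity. The general case follows because the $h_z$ span a dense subspace of $C^2(J')$.

The limiting mean and covariance of linear statistics are
\[
\fm(f)=\Big(\frac1\beta-\frac12\Big)\mu(\psi_f'),\qquad \cC(f,g)=\frac1\beta\mu(\psi_fg').
\]
Substituting $g'=-(\Xi\psi_g)'$ and symmetrizing gives
\begin{equation}\label{eq:hess}
2\beta\,\cC(f,g)=\iint\Delta\psi_f\,\Delta\psi_g\,d\mu\,d\mu+\mu(V''\psi_f\psi_g).
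\end{equation}
For $\sigma\in C_c^\infty(-1,1)$, let $U^\sigma(x)=\int\log|x-u|\,\sigma(u)du$. Since $\omega$ has logarithmic potential $-\log2$ on $[-1,1]$, and the finite Hilbert transform is injective on bounded functions,
\begin{equation}\label{eq:explicit}
\rho(y)\psi_{U^\sigma}(y)=\int_{-1}^y d(\sigma-\sigma(1)\omega),\qquad |y|<1,
\end{equation}
where $\sigma(1)$ is the total mass of $\sigma$. Put
\[
\cK(x,y)=-\log|2(x-y)|,\qquad \mathsf m(x)=\Big(\frac1\beta-\frac12\Big)\big(\log\rho(x)-\omega(\log\rho)\big),
\]
and extend $\cK$ bilinearly to measures. Integration by parts in \eqref{eq:explicit} gives
\begin{equation}\label{eq:meancov}
\fm(U^\sigma)=\sigma(\mathsf m),\qquad \beta\,\cC(U^\sigma,g)=\sigma(1)\omega(g)-\sigma(g),\qquad \beta\,\cC(U^\sigma,U^{\sigma'})=\cK(\sigma,\sigma').
\end{equation}

\subsection{Gaussian multiplicative chaos}
Let $X(\sigma)$, $\sigma\in C_c^\infty(-1,1)$, be the centered Gaussian field with covariance $\cK$. Fix a smooth even probability density $\theta$ supported in $[-1,1]$. Put $\theta_{t,x}(u)=e^t\theta(e^t(u-x))$ and $X_t(x)=X(\theta_{t,x})$. Throughout,
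\[
n=\log N,\qquad \varpi^X(x)=e^{\alpha X_n(x)-\frac{\alpha^2}2\E X_n(x)^2},\qquad
a_n=\begin{cases}1,&\alpha<\sqrt2,\\ \sqrt n,&\alpha=\sqrt2.\end{cases}
\]
For $0\le\alpha\le\sqrt2$, the measures $a_n\varpi^X(x)dx$ converge vaguely on $(-1,1)$, in probability, to a non-trivial measure that does not depend on $\theta$. This limit is the definition of $M_\alpha$. See \cite{Ber} for $\alpha<\sqrt2$, and \cite{DRSV} and \cite[Section 5]{JSW} for $\alpha=\sqrt2$.

\subsection{Outline of the proof}
The first ingredient extends the Fisher--Hartwig formula of \cite{BWW} to all $\beta$ and all integrable real exponents. For $\gamma>-1$, let
\begin{equation}\label{eq:const}
c_\beta(\gamma)=\lim_{N\to\infty}N^{-\frac{\gamma^2}{2\beta}}\prod_{j=0}^{N-1}\frac{\Gamma(1+j\beta/2)\,\Gamma(1+\gamma+j\beta/2)}{\Gamma(1+\gamma/2+j\beta/2)^2}.
\end{equation}

\begin{proposition}\label{prop:fh}
Let $\cT\in C_c^\infty(\R)$ be real and $\gamma_1,\dots,\gamma_k>-1$. Uniformly on compact sets of $k$-tuples of distinct points of $(-1,1)$,
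\begin{align*}
\E\,e^{\nu(\cT)+\sum_i\gamma_iX_N(x_i)}={}&(1+o(1))\,e^{\fm(\cT)+\frac12\cC(\cT,\cT)}\prod_{i<j}|2(x_i-x_j)|^{-\frac{\gamma_i\gamma_j}\beta}\\
&\times\prod_ic_\beta(\gamma_i)\,\big(\pi N\rho(x_i)\big)^{\frac{\gamma_i^2}{2\beta}}\,e^{\gamma_i\mathsf m(x_i)+\frac{\gamma_i}\beta(\omega(\cT)-\cT(x_i))}.
\end{align*}
\end{proposition}

To prove this, we smooth each singularity on the scale $L/N$ and remove the smooth part by a change of variables. What remains is a product of local observables, and these are asymptotically independent.

Now fix $\gamma\ne0$, the case $\gamma=0$ being trivial, and set
\[
\varpi(x)=\frac{e^{\gamma X_N(x)}}{c_\beta(\gamma)(\pi N\rho(x))^{\alpha^2/2}e^{\gamma\mathsf m(x)}},\qquad
Y(\sigma)=\operatorname{sgn}(\gamma)\sqrt\beta\,\big(\nu(U^\sigma)-\fm(U^\sigma)\big),\qquad Y_t(x)=Y(\theta_{t,x}).
\]
By Proposition \ref{prop:fh}, $\E\varpi(x)\to1$ locally uniformly, so we may study $\varpi(x)dx$ in place of $\mu_{N,\gamma}$. The second ingredient says that, under the weight $\varpi$, the field $Y$ obeys Girsanov's formula on almost all scales simultaneously. Put
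\[
\tau=n^{1/20},\qquad n_*=\lfloor n-\tau\rfloor,
\]
and let $t_0\ge1$ be an integer with $e^{-t_0}\le\frac12\operatorname{dist}(K,\{\pm1\})$.

\begin{proposition}\label{prop:stein}
Let $\alpha\le\sqrt2$ and $k\in\{0,1,2\}$. For $x\in K^k$, let $(\sigma_a)_a$ list the functions $\theta_{t,x_i}$, for integers $t_0\le t\le n_*$ and $i\le k$, together with finitely many fixed elements of $C_c^\infty(-1,1)$. Let $\Psi$ be smooth, with $\Psi$ and each of its partial derivatives of order at most two bounded by $C$. Let $\phi$ be smooth and supported in $K^k$, with $|\phi|\le C$ and $|\nabla\phi|\le Ce^\tau$. If $k=2$, assume that $|x_1-x_2|\ge e^{-\tau/2}$ on its support. Then, with $\Omega_x=\prod_i\varpi(x_i)$ and $m_a=\alpha\sum_i\cK(\sigma_a,x_i)$,
\[
\int\phi(x)\,\E\big[\Omega_x\Psi\big((Y(\sigma_a))_a\big)\big]dx=\int\phi(x)\,\E[\Omega_x]\;\E\Psi\big((X(\sigma_a)+m_a)_a\big)dx+O(e^{-\tau/3}).
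\]
\end{proposition}

For $k=0$ there is no integral, and this is the central limit theorem for $Y$. The error is smaller than every power of $n$. This matters because the critical measure is carried by events of probability about $n^{-1/2}$ under the weight. The integration over $x$ lets us move the singularities as if they were additional particles.

With these two propositions, we truncate $\varpi$ and $\varpi^X$ by the same barrier. We then show that the two truncated integrals are close in $L^2$ to the same function of finitely many linear statistics.

\section{Loop equations and changes of variables}\label{sec:transport}

\subsection{A priori estimates}
For $\psi\in C_c^\infty(\R)$, let
\begin{align}
\cB[\psi]&=\frac\beta{2N}\iint\Delta\psi\,d\cN d\cN+\Big(1-\frac\beta2\Big)\frac{\cN(\psi')}N-\frac\beta2\cN(V'\psi)\label{eq:B1}\\
&=\beta\nu(\Xi\psi)+\Big(1-\frac\beta2\Big)\frac{\cN(\psi')}N+\frac\beta{2N}\iint\Delta\psi\,d\nu\,d\nu.\label{eq:B2}
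\end{align}
The two lines agree because $\iint\Delta\psi\,d\mu\,d\mu=\mu(V'\psi)$. For bounded $F$ with bounded gradient, integration by parts gives the loop equation
\begin{equation}\label{eq:loop}
\E[F\cB[\psi]]=-\frac1N\E\sum_j\psi(\lambda_j)\partial_jF.
\end{equation}
All our errors are controlled by the following quantities:
\begin{gather*}
D(y)=\nu((-\infty,y]),\qquad \Lambda_x=\sup_{y\in\R}\frac{|D(y)-D(x)|}{\log^2(e+N|y-x|)},\\
R=\sum_{\lambda_j\notin J}\log(2+|\lambda_j|),\qquad S_x=\prod_j\min(1,N|\lambda_j-x|).
\end{gather*}

\begin{lemma}\label{le:rigid}
Uniformly in $x\in K$, we have $\E\exp\big(c(\Lambda_x^2+\sqrt NR)\big)\le C$.
\end{lemma}

This is proved in Appendix \ref{app:rigid}. The next lemma takes care of negative exponents.

\begin{lemma}\label{le:small}
Let $0\le p<1$, and let $x_1,\dots,x_k\in K$ be at mutual distance at least $2/N$. Then $\E\prod_iS_{x_i}^{-p}\le C$.
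\end{lemma}

\begin{proof}
Let $Q$ be a polynomial of degree $N-1$ with real roots, and put $F=|Q|^\beta e^{-\beta NU}$. The function $F(z)\,|\sqrt{z^2-1}/(z+\sqrt{z^2-1})|$ is bounded and subharmonic off $[-1,1]$, with boundary values $F(y)\sqrt{1-y^2}$. For $x$ in a compact subset of $(-1,1)$, harmonic measure seen from $x+i/N$ has density at most $CN(1+N^2(x-y)^2)^{-1}(1-y^2)^{-1/2}$, by the Joukowski map. Also $|Q(x)|\le|Q(x+i/N)|$, and $U$ is Lipschitz. Hence
\[
F(x)\le C\int_{-1}^1\frac{N}{1+N^2(x-y)^2}F(y)\,dy .
\]
On $[-1,1]$, the conditional density of one particle given the others is proportional to such an $F$.

Write $\prod_i\min(1,N|y-x_i|)^{-p}=1+g(y)$. Then $g\ge0$ is supported within $1/N$ of the $x_i$, and $\int g\le C/N$. So $\int gF\le\int_{-1}^1\tilde gF$, where $\tilde g(y)=C\sum_i(1+N^2(y-x_i)^2)^{-1}$. Applying this to one particle after another,
\[
\E\prod_j(1+g(\lambda_j))\le\E\prod_j(1+\tilde g(\lambda_j))\le\E e^{\cN(\tilde g)}.
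\]
Since $\cN(\tilde g)\le C\sum_i(1+\Lambda_{x_i})$, Lemma \ref{le:rigid} finishes the proof.
\end{proof}

\subsection{Admissible functions}
Take a fixed number of centers $x_1,\dots,x_k\in K$ and a number $L\in[L_0,\sqrt N]$, with $L_0$ large. Constants will not depend on $L$ or on the centers. Set
\[
\eta=\frac LN,\quad q(y)=\eta+\min_i|y-x_i|,\quad\Lambda=1+\sum_i\Lambda_{x_i},\quad\Upsilon=\Lambda^2+\sqrt NR,\quad\delta=\frac{\log^4L}L.
\]
By Lemma \ref{le:rigid}, $\E e^{c\Upsilon}\le C$. We say that a function $g$ has \emph{order $s$} if $|g|+q|g'|\le Cq^{-s}$ on $\R$. A kernel $g$ has order $s$ if $|\partial_1^i\partial_2^jg(y,y')|\le Cq(y)^{-s-i}q(y')^{-s-j}$ for $i,j\in\{0,1\}$.

\begin{lemma}\label{le:test}
Let $\frac12\le s\le3$. Functions and kernels of order $s$ satisfy, respectively,
\[
|\nu(g)|\le C\Lambda\eta^{-s}\log^2L,\qquad\Big|\iint g\,d\nu\,d\nu\Big|\le C\Lambda^2\eta^{-2s}\log^4L.
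\]
In particular, $\cN(q^{-s})\le CN\eta^{1-s}\Lambda$ for $1<s\le3$.
\end{lemma}

\begin{proof}
Let $q_i=\eta+|\cdot-x_i|$, and let $(\phi_i)$ be the partition of unity proportional to $(\eta^2+(\cdot-x_i)^2)^{-2}$. Then $\phi_i+q|\phi_i'|\le C(q/q_i)^4$, so $|(\phi_ig)'|\le Cq_i^{-s-1}$. Now use
\[
\nu(\phi_ig)=-\int(\phi_ig)'(y)\,(D(y)-D(x_i))\,dy,\qquad\int q_i^{-s-1}\log^2(e+N|y-x_i|)\,dy\le C\eta^{-s}\log^2L .
\]
For a kernel, do the same in each variable.
\end{proof}

Call a smooth real function $f$ \emph{admissible} if $|\omega(f)|\le C$, if $|f(y)|\le C\log(2+|y|)$ off $J$, and if
\[
|f^{(j)}|\le Cq^{-j}\quad(j=1,2),\qquad|\psi_f^{(j)}|\le Cq^{-j}\quad(0\le j\le3).
\]
A fixed $\cT\in C_c^\infty(\R)$ is admissible, and so is a fixed $U^\sigma$. The main example is $U^\sigma$ with $\sigma(u)=e^t\vartheta(e^t(u-x_i))$, where $\vartheta\in\{\theta,\theta'\}$ and $c\eta\le e^{-t}\le e^{-t_0}$. Here the bounds on $\psi_f$ follow from \eqref{eq:explicit} in the bulk, and from the definition of $\psi_f$ elsewhere. Linear combinations of boundedly many admissible functions, with bounded coefficients, are admissible.

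Let $f$ be admissible and $\psi=\psi_f$. With $M=\max(q(y),q(y'))$ we have
\begin{equation}\label{eq:kernel}
|\partial_1^i\partial_2^j\Delta\psi(y,y')|\le CM^{-1}q(y)^{-i}q(y')^{-j},\qquad i,j\in\{0,1\}.
\end{equation}
If $|y-y'|\le M/2$, this follows by writing $\Delta\psi$ as an average of $\psi'$. Otherwise it follows from the quotient rule. So the kernels $\Delta\psi$ and $(\Delta\psi)^2$ have orders $\frac12$ and $1$. The functions $\Delta\psi(\cdot,x)$ and $\int\Delta\psi(\cdot,y')^2\mu(dy')$ have order $1$. By \eqref{eq:inverse}, $\nu(\Xi\psi)=-\nu(f)+O(R)$. Therefore \eqref{eq:B2} and Lemma \ref{le:test} give, for admissible $f$ and $g$,
\begin{equation}\label{eq:first}
\cB[\psi_f]=-\beta\big(\nu(f)-\fm(f)\big)+O(\delta\Upsilon),\qquad\frac1N\cN(\psi_fg')=\beta\,\cC(f,g)+O(\delta\Upsilon).
\end{equation}
These bounds hold for every configuration.

\subsection{The change of variables}
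Let $\psi\in C_c^\infty(\R)$ satisfy $|\psi'|\le N/2$, and let $\Phi=\mathrm{id}+\psi/N$ act on each particle. Then $\E F=\E[(F\circ\Phi)e^{\cJ[\psi]}]$, where
\begin{equation}\label{eq:J}
\cJ[\psi]=\frac\beta2\iint\log\Big(1+\frac{\Delta\psi}N\Big)d\cN d\cN+\Big(1-\frac\beta2\Big)\cN\Big(\log\Big(1+\frac{\psi'}N\Big)\Big)-\frac{\beta N}2\cN(V\circ\Phi-V).
\end{equation}

\begin{proposition}\label{prop:transport}
Let $f$ be admissible and $\Phi=\mathrm{id}+\psi_f/(\beta N)$. For every measurable $F\ge0$,
\[
\E[Fe^{\nu(f)}]=e^{\fm(f)+\frac12\cC(f,f)}\,\E\big[(F\circ\Phi)\,e^{O(\delta\Upsilon)}\big].
\]
\end{proposition}

\begin{proof}
Put $\psi=\psi_f/\beta$, so that $|\Delta\psi|/N\le C/L$, and expand \eqref{eq:J} in $\psi$. The first order is $\cB[\psi]$. The second order of the first and last terms is
\[
-\frac\beta{4N^2}\iint(\Delta\psi)^2d\cN d\cN-\frac\beta{4N}\cN(V''\psi^2).
\]
By Lemma \ref{le:test}, replacing $\cN$ by $N\mu$ here costs $O(\delta\Upsilon)$. By \eqref{eq:hess}, the result is $-\frac12\cC(f,f)$. The remaining terms are bounded by a constant times
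\[
N^{-3}\cN(q^{-3/2})^2+N^{-2}\cN(q^{-2})+N^{-1}\le C\Lambda^2/L .
\]
By \eqref{eq:first}, it follows that $\cJ[\psi]=-\nu(f)+\fm(f)-\frac12\cC(f,f)+O(\delta\Upsilon)$. Similarly
\[
\nu(f)\circ\Phi-\nu(f)=N^{-1}\cN(\psi f')+O\big(N^{-2}\cN(q^{-2})\big)=\cC(f,f)+O(\delta\Upsilon).
\]
Adding the last two identities proves the claim.
\end{proof}

\begin{corollary}\label{cor:upper}
Fix $u\ge0$ and $p\in[0,1)$, and let $L=L_0$ be large enough in terms of $p$ and the admissibility constants. If $p>0$, assume that the centers are at mutual distance at least $4/N$. Then, for admissible $f$,
\[
\E\Big[e^{\nu(f)+u\Lambda}\prod_iS_{x_i}^{-p}\Big]\le Ce^{\fm(f)+\frac12\cC(f,f)}.
\]
\end{corollary}

\begin{proof}
The map $\Phi$ moves points by $O(1/N)$, and $\frac12\le\Phi'\le2$. Hence $\Lambda\circ\Phi\le C\Lambda$. At most $C\Lambda$ particles lie within $2/N$ of $x_i'=\Phi^{-1}(x_i)$, so $S_{x_i}\circ\Phi\ge e^{-C\Lambda}S_{x_i'}$. Now apply Proposition \ref{prop:transport}, H\"older's inequality with an exponent close to $1$ on $\prod_iS_{x_i'}^{-p}$, and Lemmas \ref{le:rigid} and \ref{le:small}.
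\end{proof}

To apply these results to $X_N$, let $\ell_\eta$ be the convolution of $\log|\cdot|$ with $\eta^{-1}\theta(\cdot/\eta)$, and put $w=\log|\cdot|-\ell_1$. Then
\[
\log|u|=\ell_\eta(u)+w(u/\eta).
\]
As $\theta$ is even, $w^{(j)}(u)=O(|u|^{-2-j})$ at infinity. Also $\int w=0$, because the Fourier transform $-\pi(1-\hat\theta(\xi))/|\xi|$ vanishes at $0$.

The function $w(u/\eta)-\log\min(1,N|u|)$ has derivative $O(1/\max(|u|,1/N))$ for $|u|\le2\eta$, and $O(\eta^2|u|^{-3})$ beyond. Integrating by parts as in Lemma \ref{le:test}, we get
\begin{equation}\label{eq:local}
\nu\big(w((\cdot-x)/\eta)\big)=\log S_x+O\big((1+\Lambda_x)\log^3L\big).
\end{equation}

\section{Fisher--Hartwig asymptotics}\label{sec:fh}

\subsection{Local statistics at distinct points}
We need bulk universality jointly at several fixed energies. We derive it from (F2), using Shcherbina's change of variables \cite{Shc} and a Mermin--Wagner argument in the style of Pfister \cite{Pf}. For an approach to universality through loop equations, see \cite{BH,HP}.

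\begin{lemma}\label{le:sine}
Let $x_1,\dots,x_k$ depend on $N$ and converge to distinct points of $(-1,1)$. Then the processes $\xi_i=\sum_j\delta_{N\rho(x_i)(\lambda_j-x_i)}$ converge jointly in law to independent copies of $\Sine$.
\end{lemma}

\begin{proof}
Tightness follows from Lemma \ref{le:rigid}. Consider a subsequential limit.

\emph{Step 1: each marginal is absolutely continuous with respect to $\Sine$.} Let a subscript $G$ refer to the potential $2x^2$, and let $T$ be the increasing map that sends $\mu_G$ to $\mu$. It extends analytically to a neighborhood of $[-1,1]$, with $T'>0$. Indeed, $\mu([x,1])^{2/3}$ and $\mu_G([x,1])^{2/3}$ are analytic coordinates at $1$, and similarly at $-1$. The function
\[
V(T(x))-2x^2-2\int\log\Delta T(x,y)\,\mu_G(dy)
\]
is constant on $[-1,1]$, because $\zeta$ and $\zeta_G$ vanish there. By analyticity it is constant on a slightly larger interval $J_1$.

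Let $\PP'$ be the law of $(T^{-1}\lambda_j)_j$ conditioned on all $\lambda_j\in T(J_1)$. Let $\PP_G'$ be the Gaussian ensemble conditioned on all $\lambda_j\in J_1$. Changing variables, $d\PP'/d\PP_G'$ is proportional to $e^Q$, where
\[
Q=\frac\beta2\iint\log\Delta T\,d\nu_G\,d\nu_G+\Big(1-\frac\beta2\Big)\nu_G(\log T').
\]
Under $\PP'$, the measure $\nu_G$ is the image of $\nu$ by $T^{-1}$. In both ensembles, Corollary \ref{cor:upper} gives $\E\nu(f)^2\le C\|f\|_{C^4}^2$ for $f$ supported in $J'$. Expanding the smooth kernel in Fourier modes and using (F1), we see that $|Q|$ has bounded expectation under both laws. So the relative entropies satisfy
\[
H(\PP'|\PP_G')+H(\PP_G'|\PP')=\E'Q-\E_G'Q\le C.
\]
The map $T$ identifies the rescaled processes at $T^{-1}(x_i)$ and $x_i$, up to $o(1)$ on compact sets. Step 1 now follows from (F2), since relative entropy decreases under maps and is lower semicontinuous.

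\emph{Step 2: the limit is invariant under translation of any single $\xi_i$.} For fixed $\psi\in C_c^\infty(-1,1)$, formula \eqref{eq:J} and the convergence $\cN/N\to\mu$ show that, in probability,
\[
\cJ[\psi]+\cJ[-\psi]\longrightarrow-\frac\beta2\Big(\iint(\Delta\psi)^2d\mu\,d\mu+\mu(V''\psi^2)\Big).
\]
Points have zero $H^{1/2}$ capacity. So, given $s\in\R$, we can make the right side arbitrarily small with $\psi=s$ near $\lim x_i$ and $\psi=0$ near the other limit points. Let $\psi$ run through such functions slowly enough as $N\to\infty$. Then $\cJ[\psi]+\cJ[-\psi]\to0$ in probability. Since $\E e^{\cJ[\pm\psi]}=1$, Fatou's lemma gives
\[
\E\big(e^{\cJ[\psi]/2}-e^{\cJ[-\psi]/2}\big)^2=2-2\E e^{(\cJ[\psi]+\cJ[-\psi])/2}\longrightarrow0.
\]
Hence $e^{\cJ[\psi]}\to1$ in probability, and so in $L^1$. Thus $\Phi$ changes $\PP$ by $o(1)$ in total variation. On compact sets it translates $\xi_i$ by $s\rho(x_i)$ and fixes the other processes. This proves Step 2.

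A stationary law that is absolutely continuous with respect to an ergodic one equals it. So each marginal is $\Sine$. Averaging over translations of $\xi_i$ alone, the ergodic theorem shows that $\xi_i$ is independent of the others.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fh}}
By compactness we may let the $x_i$ depend on $N$ and converge to distinct limits. Fix a large $L$. Below, $o(1)$ is deterministic and refers to $N\to\infty$ with $L$ fixed. Put
\[
\eta_i=\frac L{N\rho(x_i)},\qquad f=\cT+\sum_i\gamma_i\ell_{\eta_i}(\cdot-x_i),\qquad F=\exp\sum_i\gamma_i\cN\big(w((\cdot-x_i)/\eta_i)\big).
\]
As $\int w=0$, we have $N\mu(w((\cdot-x_i)/\eta_i))=o(1)$. So the expectation to be computed is $(1+o(1))\E[Fe^{\nu(f)}]$. We apply Proposition \ref{prop:transport}, and write $\psi=\psi_f/\beta$ and $x_i'=\Phi^{-1}(x_i)=x_i+O(1/N)$.

\emph{Step 1: the effect of $\Phi$ on $F$.} We have $\Phi(y)-x_i=(y-x_i')(1+\Delta\psi(y,x_i')/N)$. The functions $v(u)=uw'(u)$ and $u^2w''(u)$ are smooth, including at $0$, and decay like $u^{-2}$. Hence $w(u(1+\epsilon))=w(u)+\epsilon v(u)+O(\epsilon^2)$, uniformly in $u\neq0$. By Lemma \ref{le:test},
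\[
\cN\Big(w\Big(\frac{\Phi(\cdot)-x_i}{\eta_i}\Big)\Big)=\cN\Big(w\Big(\frac{\cdot-x_i'}{\eta_i}\Big)\Big)+\int\Delta\psi(y,x_i')\,v\Big(\frac{y-x_i'}{\eta_i}\Big)\mu(dy)+O(\delta\Upsilon).
\]
Let $\Theta(u)=\int_0^u\theta$. By \eqref{eq:explicit}, $\rho(x_i)(\psi(x_i+\eta_iu)-\psi(x_i))\to\gamma_i\Theta(u)/\beta$ locally in $C^1$. Moreover $\eta_i|\Delta\psi|\le C$ and $(x_i'-x_i)/\eta_i=O(1/L)$. So the integral equals $\gamma_i\kappa_\theta/\beta+O(1/L)+o(1)$, where $\kappa_\theta=\int\Theta w'$. We obtain
\[
F\circ\Phi=W\exp\Big(\frac{\kappa_\theta}\beta\sum_i\gamma_i^2+O(\delta\Upsilon)+o(1)\Big),\qquad W=\exp\sum_i\gamma_i\cN\big(w((\cdot-x_i')/\eta_i)\big).
\]

\emph{Step 2: the error under the weight $W$.} By \eqref{eq:local}, $\log W=\sum_i\gamma_i\log S_{x_i'}+O(\Lambda\log^3L)$. Lemmas \ref{le:rigid} and \ref{le:small} give $\|W\|_p\le e^{C\log^6L}$ for some $p>1$ independent of $L$. With Jensen's inequality they also give $\E W\ge e^{-C\log^3L}$. Let $\E_W$ denote expectation for the measure $W\,d\PP/\E W$. By H\"older's inequality, $\E_We^{c\Upsilon}\le e^{C\log^6L}$. Jensen's inequality then yields
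\[
\log\E_We^{O(\delta\Upsilon)}=O(\delta\log^6L).
\]

\emph{Step 3: the limit of $\E W$.} We claim that
\[
\E W\longrightarrow\prod_iA_L(\gamma_i),\qquad A_L(\gamma)=\E\exp\Big(\gamma\sum_{u\in\Sine}w(u/L)\Big).
\]
By Lemma \ref{le:test}, particles farther than $M\eta$ from $x_i'$ contribute $O(\Lambda L/M)$ to the $i$th term of $\log W$. Also $\Sine$ almost surely has no point at $0$. So Lemma \ref{le:sine} gives convergence of $W$ in law, and the $L^p$ bound gives convergence of its mean.

We now combine the three steps and evaluate $\fm(f)+\frac12\cC(f,f)$ by \eqref{eq:meancov}. Let $\mathcal Q_N$ be the expectation in the proposition divided by its claimed asymptotic value, with the factors $c_\beta(\gamma_i)$ omitted. Then
\begin{equation}\label{eq:bL}
\log\mathcal Q_N=\sum_ib_L(\gamma_i)+O(L^{-1}\log^{10}L)+o(1),
\end{equation}
where
\[
b_L(\gamma)=\log A_L(\gamma)+\frac{\gamma^2}{2\beta}\Big(2\kappa_\theta-\log(2\pi L)-\iint\log|u-u'|\,\theta(u)\theta(u')\,du\,du'\Big).
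\]
The left side of \eqref{eq:bL} does not involve $L$. The case $k=1$ therefore shows that $b_L(\gamma)$ has a finite limit $b(\gamma)$ as $L\to\infty$. This proves the proposition with $e^{b(\gamma)}$ in place of $c_\beta(\gamma)$, which is all that Theorem \ref{th:main} requires.

\emph{Step 4: the constant.} We repeat the argument, with $k=1$ and $\cT=0$, for the circular $\beta$-ensemble on $\R/2\pi\mathbb Z$. Take $V=0$, $\rho=1/(2\pi)$, $\omega=\mu$ and $R=0$. Replace $\log|u|$ by $\log|2\sin\frac u2|$, and replace $1/u$ by $\frac12\cot\frac u2$ in $\Delta\psi$ and $h_z$. The changes are as follows.
\begin{itemize}
\item Now $\Delta h_z(y,y')=h_z(y)h_z(y')+\frac14$. So Step 3 of Appendix \ref{app:rigid} applies with $P=u^2+\frac14$, $m=-\tilde m=-i/2$, $b=1$ and $\mathsf e=0$. Steps 1 and 2 there are not needed, and Lemma \ref{le:rigid} follows from Step 4.
\item In Lemma \ref{le:small}, we use the subharmonicity of $|Q|^\beta$ in the unit disc, and $|Q(z)|\le C|Q((1-1/N)z)|$ for $|z|=1$.
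\item The field $\psi_f$ is still the primitive \eqref{eq:explicit}, and $\fm=0$. In the second order term of \eqref{eq:J}, the kernel $(\Delta\psi)^2$ becomes $(\psi(y)-\psi(y'))^2/(4\sin^2\frac{y-y'}2)$. It obeys the same bounds, and \eqref{eq:hess} becomes Parseval's identity.
\item The local part of the logarithm is $w(u/\eta_1)+O(\eta^2)$, and $N\eta^2\to0$. The kernel $\cK$ becomes $-\log|2\sin\frac{x-y}2|$. Lemma \ref{le:sine} is replaced by (F2).
\end{itemize}
Since $\eta_1=2\pi L/N$, we obtain \eqref{eq:bL}, with the same $b_L$, for $\mathcal Q_N=N^{-\gamma^2/(2\beta)}\E\prod_j|1-e^{i\lambda_j}|^\gamma$. By the Morris integral (see \cite[Section 2]{CMNN}), this expectation is the product in \eqref{eq:const}. Hence $e^{b(\gamma)}=c_\beta(\gamma)$.\qed

\section{Gaussian approximation under the singular weight}\label{sec:stein}

Let $n_0=n-\log L_0$. By \eqref{eq:local} with $L=L_0$,
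\begin{equation}\label{eq:wbound}
\varpi(x)\le Ce^{\alpha Y_{n_0}(x)-\alpha^2n/2+C\Lambda_x}S_x^\gamma .
\end{equation}
For $t,u\ge t_0$ and $r=-\log|x-y|$, we have
\begin{equation}\label{eq:cov}
\cK(\theta_{t,x},\theta_{u,y})=\min(t,u,r)+O(1),\qquad\cK(\theta_{t,x},y)=\min(t,r)+O(1).
\end{equation}
Corollary \ref{cor:upper} therefore gives
\begin{equation}\label{eq:two}
\E[\varpi(x)\varpi(y)]\le C|x-y|^{-\alpha^2},\qquad x,y\in K,\quad|x-y|\ge4/N.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:stein}]
We use Section \ref{sec:transport} with centers $x_i$ (any one center if $k=0$) and $L=e^\tau$. All the functions $f_a=U^{\sigma_a}$ are then admissible. By \eqref{eq:wbound} and Corollary \ref{cor:upper}, $\|\Omega_x\|_p\le N^C$ on the support of $\phi$, for some $p>1$. Since $\PP(\Upsilon>n^2)\le Ce^{-cn^2}$, H\"older's inequality and \eqref{eq:two} give
\begin{equation}\label{eq:errmass}
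\int_{\operatorname{supp}\phi}\E[\Omega_x\Upsilon]\,dx\le Cn^2e^{\tau/2}.
\end{equation}

Put $\psi_a=\operatorname{sgn}(\gamma)\psi_{f_a}/\sqrt\beta$, and consider the vector field
\[
\mathcal D_a=\frac1N\sum_j\psi_a(\lambda_j)\partial_{\lambda_j}+\frac1N\sum_i\psi_a(x_i)\partial_{x_i}.
\]
It is tangent to the hyperplanes $\lambda_j=\lambda_l$ and $\lambda_j=x_i$. For fixed $N$, the logarithmic derivative along it of the density of $\Omega_x\,d\PP\,dx$ is bounded. So we may integrate by parts, by differentiating the change of variables given by its flow.

We compute the terms that arise. Using $U'=V'/2$, \eqref{eq:inverse} and Lemma \ref{le:test},
\[
\gamma\,\mathcal D_aX_N(x_i)=\gamma\,\Xi\psi_a(x_i)+\frac\gamma N\nu(\Delta\psi_a(\cdot,x_i))=\alpha\cK(\sigma_a,x_i)+O(\delta\Upsilon).
\]
Hence $\mathcal D_a\log\Omega_x=m_a+O(\delta\Upsilon)$. By \eqref{eq:first}, the divergence in $\lambda$ with respect to $\PP$ is $\cB[\psi_a]=-Y(\sigma_a)+O(\delta\Upsilon)$.

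The functions $\sigma_a$ depend on $x$. The total $x$-derivatives of $\psi_a(x_i)$ and $m_b$ are $O(1/\eta)$. Those of $Y(\sigma_b)$ are $O(\Lambda\eta^{-1}\log^2L)$, by Lemma \ref{le:test}. Those of $X(\sigma_b)$ are $O(1/\eta)$ in $L^2$. In $\mathcal D_a$ all of these are divided by $N$, and $N\eta=L$. Using \eqref{eq:first} once more, we get
\begin{equation}\label{eq:DY}
\mathcal D_aY(\sigma_b)=\cK(\sigma_a,\sigma_b)+O(\delta\Upsilon).
\end{equation}
For test functions $F(x,\lambda)$ supported in $x\in\operatorname{supp}\phi$, the integration by parts reads
\begin{equation}\label{eq:ibp}
\int\E[\Omega_x(Y(\sigma_a)-m_a)F]\,dx=\int\E[\Omega_x\mathcal D_aF]\,dx+O(\delta)\int\E[\Omega_x\Upsilon|F|]\,dx.
\end{equation}

Take $X$ independent of $\lambda$. For $u\in[0,1]$, set
\[
Z_a^u=m_a+\sqrt u\,(Y(\sigma_a)-m_a)+\sqrt{1-u}\,X(\sigma_a),\qquad\mathcal I(u)=\int\phi\,\E[\Omega_x\Psi(Z^u)]\,dx.
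\]
Then
\[
2\mathcal I'(u)=\sum_a\int\phi\,\E\Big[\Omega_x\Big(\frac{Y(\sigma_a)-m_a}{\sqrt u}-\frac{X(\sigma_a)}{\sqrt{1-u}}\Big)\partial_a\Psi(Z^u)\Big]dx.
\]
To the first term apply \eqref{eq:ibp} with $F=\phi\,\partial_a\Psi(Z^u)$, conditionally on $X$, and then \eqref{eq:DY}. To the second apply Gaussian integration by parts. Both have the main term $\sum_b\cK(\sigma_a,\sigma_b)\partial_a\partial_b\Psi(Z^u)$, so the main terms cancel. There are $O(n^2)$ pairs $(a,b)$, and $|\nabla\phi|/N\le C\delta$. By \eqref{eq:errmass}, $|\mathcal I'(u)|\le Cu^{-1/2}n^4\delta e^{\tau/2}$. As $\delta=\tau^4e^{-\tau}$, we conclude that $\mathcal I(1)-\mathcal I(0)=O(e^{-\tau/3})$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

Let $I\subset(-1,1)$ be a closed interval of length at most $\frac12$, let $K$ be a closed interval in its interior, and let $\varphi\ge0$ be smooth and supported in $K$. Increase $t_0$ so that $\theta_{t_0,x}$ is supported in $I$ for $x\in K$. Unless stated otherwise, $0<\alpha\le\sqrt2$.

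We use the scale decomposition of Bacry and Muzy \cite{BM}. Let $(B_t)_{t\ge1}$ be continuous centered Gaussian fields on $I$, with independent increments in $t$, such that
\[
\E B_t(x)B_t(y)=(1-2|x-y|)_++\int_{\log2}^t(1-e^u|x-y|)_+du .
\]
This increases to $\cK(x,y)$. After enlarging the probability space, we may thus assume that $X=\lim_tB_t$ on $I$. Let $\cF_j=\sigma(B_t:t\le j)$. The field $X-B_j$ is independent of $\cF_j$, and has range of dependence $e^{-j}$. The law of the sequence $\sW_t=(X-B_j)(\theta_{j+t,x})$, $t=0,1,\dots$, does not depend on $j\ge t_0$ or $x\in K$. We need the following ballot estimates, proved in Appendix \ref{app:ballot}.

\begin{lemma}\label{le:ballot}
For $h,m,s\ge1$, let $\mathcal A$ be the event that $\sW_t\le h+t^{1/10}$ for all $t\le m$. Then
\[
\PP(\mathcal A)\le\frac{Ch}{\sqrt m},\qquad\PP\big(\mathcal A,\ \sW_t\ge-h-2t^{1/10}\text{ for some }t\in[s,m]\big)\le\frac{Ch^4s^{-1/10}}{\sqrt m}.
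\]
\end{lemma}

\subsection{Truncation}
Let $\mathsf g:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $Z\in\{X,Y\}$, a large integer $s$ and a large $h$, define
\[
G_x(Z)=\mathsf g\Big(\log\sum_{t=s}^{n_*}e^{Z_t(x)-\sqrt2t+t^{1/10}}\Big),\qquad
\bar G_x(Z)=\mathsf g\Big(\log\sum_{t=t_0}^{n_*}e^{Z_t(x)-\sqrt2t-t^{1/10}-2h}\Big).
\]
As functions of $(Z_t(x))_t$, they are Lipschitz for the supremum norm, uniformly in $N$, and they satisfy the assumptions on $\Psi$ in Proposition \ref{prop:stein}. If $G_x\ne0$, then $Z_t(x)\le\sqrt2t-t^{1/10}$ for all $t\in[s,n_*]$. If $G_x\neq1$, then $Z_t(x)\ge\sqrt2t-2t^{1/10}$ for some such $t$.

By \eqref{eq:wbound} and Corollary \ref{cor:upper}, $\E[\varpi(x)S_x^{-c}]\le C$ for a small $c>0$. So we can fix $C_0$ such that $\varpi^Y(x)=\varpi(x)\one\{S_x\ge n^{-C_0}\}$ satisfies
\begin{equation}\label{eq:cut}
\E[\varpi(x)-\varpi^Y(x)]\le Cn^{-2},\qquad\varpi^Y(x)\le Cn^{C_0}e^{\alpha Y_{n_0}(x)-\alpha^2n/2+C\Lambda_x}.
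\end{equation}
The truncated integrals are
\[
\cM^Z=a_n\int\varphi(x)\varpi^Z(x)G_x(Z)\,dx,\qquad Z\in\{X,Y\}.
\]

\begin{lemma}\label{le:trunc}
The differences $a_n\int\varphi\varpi-\cM^Y$ and $a_n\int\varphi\varpi^X-\cM^X$ tend to zero in probability, as first $N\to\infty$ and then $s\to\infty$.
\end{lemma}

\begin{proof}
We treat $Y$. For $X$ the proof is the same, with exact Gaussian formulas.

We have $\sup_Ke^{\sqrt2Y_t}\le C\int_K(1+|Y_t'|)e^{\sqrt2Y_t}$. Here $e^{-t}Y_t'(x)=Y(\sigma)$ with $\sigma=-e^t\theta'(e^t(\cdot-x))$, and $\cK(\sigma,\sigma)$ and $\cK(\sigma,\theta_{t,x})$ are bounded. Using $|y|\le e^y+e^{-y}$, Corollary \ref{cor:upper} gives $\E\sup_Ke^{\sqrt2Y_t}\le Ce^{2t}$. Since $\sum_tt^{-\sqrt2}<\infty$, Markov's inequality gives
\begin{equation}\label{eq:envelope}
\PP\big(Y_t(x)\le\sqrt2t+\log t+h\text{ for all }x\in K\text{ and all integers }t\in[t_0,n_*]\big)\ge1-Ce^{-h}.
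\end{equation}
For large $h$, we have $\bar G_x(Y)=1$ for all $x\in K$ on this event.

In view of \eqref{eq:cut}, it remains to bound $a_n\int\varphi\,\E[\varpi\bar G_x(1-G_x)]dx$ for fixed $h$. By Proposition \ref{prop:stein} and \eqref{eq:cov}, it is at most $o(1)$ plus $Ca_n$ times the supremum over $x\in K$ of the probability that
\begin{align*}
X_t(x)&\le(\sqrt2-\alpha)t+t^{1/10}+2h+C&&\text{for all }t\in[t_0,n_*],\\
X_t(x)&\ge(\sqrt2-\alpha)t-2t^{1/10}-C&&\text{for some }t\in[s,n_*].
\end{align*}
If $\alpha<\sqrt2$, this probability is at most $Ce^{-cs}$. If $\alpha=\sqrt2$, condition on $\cF_{t_0}$ and use Lemma \ref{le:ballot}, with $2h+C+\|B_{t_0}\|_\infty$ in place of $h$. This gives the bound $C_hs^{-1/10}/\sqrt n$. Now let $N$, $s$ and $h$ tend to infinity, in that order.
\end{proof}

\subsection{Second moments}
For $x,y\in K$, write $r=-\log|x-y|$ and
\[
\Gamma^Z(x,y)=a_n^2\,\E[\varpi^Z(x)\varpi^Z(y)G_x(Z)G_y(Z)].
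\]

\begin{lemma}\label{le:second}
For fixed $s$ and $Z\in\{X,Y\}$, we have $\iint_{r\ge\tau/3}\Gamma^Z\,dx\,dy\to0$. For large $N$,
\[
\Gamma^X(x,y)\le Ce^{r-cr^{1/10}}\quad\text{if }s-2\le r\le\tau,\qquad\Gamma^X(x,y)\le C_s\quad\text{if }r<s-2,
\]
where $C$ and $c$ do not depend on $s$.
\end{lemma}

\begin{proof}
Let $r\ge s-2$. Put $j=\min(\lceil r\rceil+2,n_*)$ and $\kappa=(2\alpha-\sqrt2)_+$. On $\{G_x\ne0\}$, the product $\varpi^Z(x)\varpi^Z(y)$ is at most
\[
\Pi^Z=\varpi^Z(x)\varpi^Z(y)\,e^{-\kappa(Z_j(x)-\sqrt2j+j^{1/10})}.
\]
If $r\le n_*$, then \eqref{eq:cov} gives
\[
\log\E\Pi^X=\big(\alpha^2-2\alpha\kappa+\tfrac12\kappa^2+\sqrt2\kappa\big)r-\kappa r^{1/10}+O(1).
\]
The coefficient of $r$ is $1-(\sqrt2-\alpha)^2$ if $\kappa>0$, and is $\alpha^2\le\frac12$ if $\kappa=0$. For $r>n_*$, the same computation gives the value at $r=n_*$, plus at most $\alpha^2\tau+C$. Hence
\begin{equation}\label{eq:Pi}
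\E\Pi^X\le\begin{cases}Ce^{r-cr^{1/10}},&r\le n_*,\\ Ce^{n_*-cn^{1/10}+2\tau},&r>n_*.\end{cases}
\end{equation}
By \eqref{eq:cut} and Corollary \ref{cor:upper} with $p=0$, the same bounds hold for $\E\Pi^Y$ up to a factor $Cn^{2C_0}$. So the integral over $r\ge\tau/3$ is at most
\[
Cn^{2C_0+1}\Big(\int_{\tau/3}^\infty e^{-cr^{1/10}}dr+e^{-cn^{1/10}+2\tau}\Big)\longrightarrow0.
\]

For $\alpha<\sqrt2$, the pointwise bounds follow from \eqref{eq:Pi} and \eqref{eq:cov}. Let $\alpha=\sqrt2$ and $s-2\le r\le\tau$. We must compensate for the factor $a_n^2=n$. Under the law tilted by $\Pi^X$, both $X_t(x)$ and $X_t(y)$ have mean $\sqrt2t+O(1)$ for $j\le t\le n_*$. Thus
\[
\Gamma^X(x,y)\le n\,\E\Pi^X\cdot\PP\big(X_t(x)\le C\text{ and }X_t(y)\le C\text{ for }j\le t\le n_*\big).
\]
Since $|x-y|>3e^{-j}$, the two sequences are independent given $\cF_j$. Let $b$ be the supremum of $|B_j|$ within distance $e^{-j}$ of $\{x,y\}$. The increments of $B_j$ have variance at most $Ce^j$ times the distance, so $\E b^2\le Cj$. By Lemma \ref{le:ballot}, the probability is at most $C\E(1+b)^2/n\le Cj/n$. The factor $j$ is absorbed by decreasing $c$. For $r<s-2$, argue in the same way with $\kappa=0$ and $j=s$; the means are then $\sqrt2t+O(s)$.
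\end{proof}

By a \emph{cylinder function} we mean a map $H(Z)=H_0(Z(\sigma_1),\dots,Z(\sigma_l))$, where $H_0\in C_c^\infty(\R^l)$ and $\sigma_i\in C_c^\infty(-1,1)$ do not depend on $N$.

\begin{lemma}\label{le:cyl}
Let $\epsilon>0$, and let $s$ be large enough. Every sequence $N\to\infty$ has a subsequence along which $\limsup\|\cM^X-H(X)\|_2\le\epsilon$ for some cylinder function $H$.
\end{lemma}

\begin{proof}
Given $\cF_s$, the variables $\varpi^X(x)G_x(X)$ at points more than $3e^{-s}$ apart are independent. Lemma \ref{le:second} therefore gives
\[
\E\big(\cM^X-\E[\cM^X|\cF_s]\big)^2\le C\int_{s-2}^\infty e^{-cr^{1/10}}dr+o(1),
\]
which is eventually below $\epsilon^2/4$ if $s$ is large.

Write $\E[\cM^X|\cF_s]=\mathsf H_N(B_s)$, with $\mathsf H_N$ a function on $C(I)$. By Girsanov's formula for $X-B_s$,
\[
\mathsf H_N(b)=\int\varphi(x)\,e^{\alpha b(\theta_{n,x})-\frac{\alpha^2}2\E B_s(\theta_{n,x})^2}\,a_n\E[G_x]\,dx,
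\]
where $G_x$ is evaluated on the sequence $b(\theta_{t,x})+\sW_{t-s}+\alpha(t-s)+O(1)$. The $O(1)$ is deterministic and does not depend on $b$. By Lemma \ref{le:ballot}, $a_n\PP(G_x\ne0)\le C_s(1+\|b\|_\infty)$. As $G_x$ is Lipschitz, the $\mathsf H_N$ are uniformly Lipschitz on bounded sets, and $\mathsf H_N(b)\le C_se^{2\|b\|_\infty}$. Since $C(I)$ is separable, a subsequence converges pointwise. By dominated convergence, $\mathsf H_N(B_s)$ then converges in $L^2$ to some $\mathsf H$.

The variable $\cM^X$ is a function of $X$, so $\|\cM^X-\E[\mathsf H|X]\|_2\le\|\cM^X-\mathsf H\|_2$. Finally, approximate $\E[\mathsf H|X]$ by a cylinder function, to within $\epsilon/2$ in $L^2$.
\end{proof}

\begin{lemma}\label{le:transfer}
For fixed $s$ and every cylinder function $H$,
\[
\E(\cM^Y-H(Y))^2\le\E(\cM^X-H(X))^2+o(1).
\]
\end{lemma}

\begin{proof}
We expand the square and use Proposition \ref{prop:stein} with $k=0,1,2$. The case $k=0$ gives $\E H(Y)^2\to\E H(X)^2$.

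Weighting by $\varpi^X(x)$ shifts $X(\sigma_a)$ by $\alpha\cK(\sigma_a,\theta_{n,x})=\alpha\cK(\sigma_a,x)+O(e^{-\tau})$. So \eqref{eq:cut} and the case $k=1$ give
\[
\E[\cM^YH(Y)]=\int\varphi(x)\,\E\varpi(x)\;a_n\E[\varpi^X(x)G_x(X)H(X)]\,dx+o(1).
\]
Here $\E\varpi(x)\to1$ uniformly, and $a_n\E[\varpi^X(x)G_x(X)]\le C_s$ by Lemma \ref{le:ballot}. So the right side equals $\E[\cM^XH(X)]+o(1)$.

For the second moment, let $\phi(x,y)$ be $\varphi(x)\varphi(y)$ times a smooth cutoff, equal to $1$ for $r\le\tau/3$ and to $0$ for $r\ge\tau/2$. By Lemma \ref{le:second}, the bound $\varpi^Y\le\varpi$, and the case $k=2$,
\[
\E(\cM^Y)^2\le\iint\phi(x,y)\,\frac{\E[\varpi(x)\varpi(y)]}{\E[\varpi^X(x)\varpi^X(y)]}\,\Gamma^X(x,y)\,dx\,dy+o(1).
\]
The ratio is bounded on the support of $\phi$, by \eqref{eq:two}. It tends to $1$ for $x\ne y$, by Proposition \ref{prop:fh}. By Lemma \ref{le:second}, $\phi\Gamma^X$ is dominated by an integrable function independent of $N$. Hence $\E(\cM^Y)^2\le\E(\cM^X)^2+o(1)$.
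\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\alpha\le\sqrt2$. Any non-negative $\varphi\in C_c^\infty(-1,1)$ is a finite sum of functions of the type considered above. Let $\epsilon>0$. By Lemmas \ref{le:trunc}, \ref{le:cyl} and \ref{le:transfer}, every sequence $N\to\infty$ has a subsequence along which
\[
\PP\Big(\Big|a_n\int\varphi\varpi-H(Y)\Big|>\epsilon\Big)\le\epsilon,\qquad\PP\Big(\Big|a_n\int\varphi\varpi^X-H(X)\Big|>\epsilon\Big)\le\epsilon,
\]
where $H$ is a finite sum of cylinder functions. We know that $H(Y)\to H(X)$ in law, and that $a_n\int\varphi\varpi^X\to M_\alpha(\varphi)$ in probability. Since $\epsilon$ and the sequence were arbitrary, $a_n\int\varphi\varpi\to M_\alpha(\varphi)$ in law. The same holds for $a_n\mu_{N,\gamma}(\varphi)$, because $\E\varpi\to1$ locally uniformly. This is convergence in law for the vague topology, and proves (ii).

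For (i), note that $\E\mu_{N,\gamma}$ is Lebesgue measure. By Markov's inequality the mass near $\pm1$ is small in probability, uniformly in $N$. So the convergence also holds for the weak topology.

For (iii), put $\kappa=\alpha-\sqrt2>0$. By \eqref{eq:wbound} and Corollary \ref{cor:upper},
\[
\E\big[\varpi(x)e^{-\kappa(Y_{n_*}(x)-\sqrt2n_*)}\big]\le Ce^{-\kappa^2n_*/2}.
\]
The proof of \eqref{eq:envelope} did not involve $\alpha$. Restricted to the event there, $\int_K\varpi$ has expectation at most $C_hn^\kappa e^{-\kappa^2n_*/2}\to0$. So $\mu_{N,\gamma}(K)\to0$ in probability. Finitely many such $K$ cover any compact subset of $(-1,1)$, and the edges are treated as in (i).
\end{proof}

\appendix

\section{Proof of Lemma \ref{le:rigid}}\label{app:rigid}

We follow the method of \cite{BMP}. We include the argument because we need Gaussian tails for deviations of every size, with no assumption on $V'$ at infinity.

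\emph{Step 1: the energy.} Let $\mathcal E=NR+\sup\nu(g)^2$, where the supremum is over real $g$ supported in $J'$ with $\|g\|_{C^1}\le1$. The density \eqref{eq:law} is proportional to $e^{-\beta\mathcal H/2}$, where
\[
\mathcal H=N\cN(\zeta)-\iint_{y\ne y'}\log|y-y'|\,d\nu\,d\nu.
\]
Jensen's inequality with respect to $\mu^{\otimes N}$ gives $\int e^{-\beta\mathcal H/2}d\lambda\ge e^{-CN}$.

Obtain $\tilde\nu$ from $\nu$ by spreading each particle over a circle of radius $1/N$ in $\mathbb C$. Its logarithmic energy $\mathcal E_0$ is non-negative, since $\tilde\nu$ has mass zero. As $\log|\cdot|$ is subharmonic and $U$ is Lipschitz,
\[
\mathcal H\ge N\cN(\zeta)+\mathcal E_0-CN\log N.
\]
Extending $g$ to a compactly supported function on $\mathbb C$ and using Cauchy--Schwarz for the Dirichlet form gives $\nu(g)^2\le C(1+\mathcal E_0)$. Also $\zeta(y)\ge c\log(2+|y|)$ off $J$. It follows that $\E e^{c\mathcal E}\le e^{CN\log N}$, so
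\begin{equation}\label{eq:energy}
\|\mathcal E/N\|_{p}\le C(\log N+p/N),\qquad p\ge1.
\end{equation}
By (F1), Cauchy--Schwarz and Jensen's inequality, $\E e^{\sqrt NR}\le1+Ce^{-cN+C\sqrt N\log N}\le C$.

\emph{Step 2: smooth statistics.} Let $f$ be real and supported in $J'$, with sufficiently many derivatives bounded by $C$. Expand $\chi(y)\chi(y')\Delta\psi_f(y,y')$ in Fourier modes. The rest of $\Delta\psi_f$ is bounded and vanishes on $J^2$. Hence $|\iint\Delta\psi_f\,d\nu\,d\nu|\le C\mathcal E$, and $\cB[\psi_f]=-\beta\nu(f)+O(1+\mathcal E/N)$. For an integer $p\ge1$, the loop equation \eqref{eq:loop} with $F=\nu(f)^{2p-1}$ gives
\[
\E\nu(f)^{2p}\le Cp\,\E\nu(f)^{2p-2}+C\,\E\big[|\nu(f)|^{2p-1}(1+\mathcal E/N)\big].
\]
For $p\le N^2$ we use H\"older's inequality and \eqref{eq:energy}, and for $p>N^2$ we use $|\nu(f)|\le CN$. In both cases,
\begin{equation}\label{eq:smooth}
\|\nu(f)\|_{2p}\le C(\sqrt p+\log N).
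\end{equation}

\emph{Step 3: the local law.} Let $z=x+i\eta$ with $|x|\le1$ and $1/N\le\eta\le\eta_0$, where $\eta_0$ is a small constant. Put
\[
u=\cN(h_z)/N,\qquad m=\mu(h_z),\qquad\tilde m=V'(z)-m,\qquad v=|u-m|,\qquad b=|z^2-1|^{1/2}\ge\sqrt\eta.
\]
The numbers $m$ and $\tilde m$ equal $\frac12V'(z)\mp\pi d(z)\sqrt{z^2-1}$, and $\arg\sqrt{z^2-1}\in[\frac\pi4,\frac{3\pi}4]$. Thus $\operatorname{Im}\tilde m\ge cb$ and $|m-\tilde m|\le Cb$. Since $\operatorname{Im}u<0$, the quantity $P=(u-m)(u-\tilde m)$ satisfies
\begin{equation}\label{eq:stab}
|P|\asymp v(b+v),\qquad\text{and}\qquad|\operatorname{Im}u|+|2u-V'(z)|\le C(b+v).
\end{equation}

Let $g_z=\chi h_z\,(V'-V'(z))$, which is smooth uniformly in $z$. On $J^2$ we have $\Delta(\chi h_z)(y,y')=h_z(y)h_z(y')$. In particular $m^2=V'(z)m+\mu(g_z)$, so $P=u^2-V'(z)u-\mu(g_z)$. Using \eqref{eq:B1} and $\cN(|h_z|^2)=N|\operatorname{Im}u|/\eta$, we find
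\[
\frac2{\beta N}\cB[\chi h_z]=P+O\Big(\frac{|\operatorname{Im}u|}{N\eta}+\mathsf e\Big),\qquad\mathsf e=\frac{|\nu(g_z)|+R}N.
\]
Apply \eqref{eq:loop} with $F=P^{p-1}\bar P^p$, noting that $\partial_jP=(2u-V'(z))h_z(\lambda_j)^2/N$. By \eqref{eq:stab},
\[
\E|P|^{2p}\le C\,\E\Big[|P|^{2p}\Big(\frac1{N\eta v}+\frac p{(N\eta v)^2}\Big)\Big]+C\,\E[|P|^{2p-1}\mathsf e].
\]
Let $\epsilon=A\sqrt p/(N\eta)$, with $A$ a large constant. The event $\{v>\epsilon\}$ contributes at most $\frac12\E|P|^{2p}$ to the first term. Its complement contributes at most $(C\epsilon(b+\epsilon))^{2p}$. Hence $\|P\|_{2p}\le C\epsilon(b+\epsilon)+C\|\mathsf e\|_{2p}$. Since $v\le\epsilon+C|P|/(b+\epsilon)$, the bounds \eqref{eq:energy} and \eqref{eq:smooth} give
\begin{equation}\label{eq:locallaw}
\|\eta\,\nu(h_z)\|_{2p}\le C(\sqrt p+\sqrt\eta\log N).
\end{equation}
(For $p>N^2$ this is trivial, because $|\eta\nu(h_z)|\le2N$.)

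\emph{Step 4: the counting function.} Let $z=y+i/N$ and $t=N(y-\lambda)$. Then
\[
\arg(z-\lambda)=\pi\one_{\lambda>y}+\frac t{1+t^2}+O\Big(\frac1{1+t^2}\Big),\qquad\frac{h_z(\lambda)}N=\frac{t-i}{1+t^2}.
\]
So $\pi D(y)=-\operatorname{Im}\nu(\log(z-\cdot))+O(1+|\nu(h_z)|/N)$. For $x,y\in[-1,1]$, integrate \eqref{eq:locallaw} along the rectangular path from $x+i/N$ to $y+i/N$ of height $\min(\eta_0,\max(|x-y|,1/N))$. Since $|x-y|^{1/2}\log N\le C\log(e+N|x-y|)$, this gives
\[
\|D(y)-D(x)\|_{2p}\le C\sqrt p\,\log(e+N|x-y|).
\]
In particular, if $y=x+l/N\in[-1,1]$, then
\[
\PP\big(|D(y)-D(x)|>A\log^2(e+|l|)\big)\le C\exp\big(-cA^2\log^2(e+|l|)\big).
\]
Take a union bound over integers $l$ and over the two points $y=\pm1$. Monotonicity of the counting function handles the other $y\in[-1,1]$, up to $O(1)$. For $|y|>1$ we have $|D(y)|\le|D(1)-D(-1)|$, and $\log(e+N|x-y|)\ge c\log N$ when $x\in K$. We conclude that $\PP(\Lambda_x>A)\le Ce^{-cA^2}$. Together with Step 1, this proves the lemma.\qed

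\section{Proof of Lemma \ref{le:ballot}}\label{app:ballot}

Write $a=1/10$. For a standard Gaussian random walk $\Sigma_t$, a fixed $A\ge0$, and $h\ge1$, we use the classical estimates
\begin{equation}\label{eq:rw}
\PP(\Sigma_t\le h+At^a\text{ for }t\le m)\le\frac{Ch}{\sqrt{m+1}},\qquad\PP\Big(\max_{u\le t}\Sigma_u\le h,\ \Sigma_t\ge-h\Big)\le\frac{Ch^3}{t^{3/2}};
\end{equation}
see for example \cite[Section 3]{Mal}.

The layers $B^{(u)}=B_{j+u}-B_{j+u-1}$, $u\ge1$, are independent, and $\Sigma_t=\sum_{u\le t}B^{(u)}(x)$ is a standard Gaussian random walk. We have
\[
\sW_t-\Sigma_t=\sum_{u\ge1}e_{t,u},\qquad e_{t,u}=B^{(u)}(\theta_{j+t,x})-\one_{u\le t}B^{(u)}(x).
\]
The covariance of $B^{(u)}$ is bounded by $1$, is $e^{j+u}$-Lipschitz, and vanishes beyond distance $e^{1-j-u}$. Hence $\E e_{t,u}^2\le Ce^{-|t-u|}$. The variables $E_u=\sup_te^{|t-u|/4}|e_{t,u}|$ are therefore uniformly sub-Gaussian, and $E_u$ depends only on the layer $u$.

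Let $\mathsf l$ be the largest $l\ge1$ with $\max_{u\le l}E_u>l^a$, and let $\mathsf l=0$ if there is none. It is almost surely finite. We have $E_u\le\max(u,\mathsf l+1)^a$ for all $u$, so
\begin{equation}\label{eq:slack}
|\sW_t-\Sigma_t|\le C(t+\mathsf l+1)^a\qquad\text{for all }t.
\end{equation}
On $\mathcal A\cap\{\mathsf l=l\}$, this gives $\Sigma_{l+t}-\Sigma_l\le h+|\Sigma_l|+C(l+1)^a+Ct^a$ for $t\le m-l$. The event $\{\max_{u\le l}E_u>l^a\}$ depends only on the first $l$ layers, and has probability at most $Ce^{-cl^{2a}}$. Conditioning on these layers, \eqref{eq:rw} and Cauchy--Schwarz give
\[
\PP(\mathcal A,\ \mathsf l=l)\le\frac{Che^{-cl^{2a}}}{\sqrt{1+(m-l)_+}}.
\]
Summing over $l$ proves the first bound of the lemma. It also shows that $\PP(\mathcal A,\ \mathsf l>s)\le Chs^{-1}m^{-1/2}$.

Now suppose that $\mathcal A$ holds, that $\mathsf l\le s$, and that $\sW_t\ge-h-2t^a$ for some $t\in[s,m]$. Put $H=C(h+t^a)$. By \eqref{eq:slack},
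\[
\max_{u\le t}\Sigma_u\le H,\qquad\Sigma_t\ge-H,\qquad\Sigma_{t+u}-\Sigma_t\le2H+Cu^a\quad\text{for }u\le m-t.
\]
By \eqref{eq:rw} and a union bound over $t$, the probability of this is at most
\[
C\sum_{t=s}^m\frac{h^4t^{4a-3/2}}{\sqrt{m-t+1}}\le\frac{Ch^4s^{-1/10}}{\sqrt m}.
\]
This proves the second bound.\qed

\begin{thebibliography}{99}
\bibitem{AS} T. Assiotis and K. Suzuki, Sine beta is tail trivial. arXiv:2610.10849.
\bibitem{BM} E. Bacry and J.-F. Muzy, Log-infinitely divisible multifractal processes. Comm. Math. Phys. 236 (2003).
\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet, Transport maps for $\beta$-matrix models and universality. Comm. Math. Phys. 338 (2015).
\bibitem{BLS} F. Bekerman, T. Lebl\'e and S. Serfaty, CLT for fluctuations of $\beta$-ensembles with general potential. Electron. J. Probab. 23 (2018).
\bibitem{Ber} N. Berestycki, An elementary approach to Gaussian multiplicative chaos. Electron. Commun. Probab. 22 (2017).
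\bibitem{BWW} N. Berestycki, C. Webb and M. D. Wong, Random Hermitian matrices and Gaussian multiplicative chaos. Probab. Theory Related Fields 172 (2018).
\bibitem{BG} G. Borot and A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the one-cut regime. Comm. Math. Phys. 317 (2013).
\bibitem{BF} P. Bourgade and H. Falconet, Liouville quantum gravity from random matrix dynamics. arXiv:2206.03029.
\bibitem{BH} P. Bourgade and J. Huang, Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem{BLZ} P. Bourgade, P. Lopatto and O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. arXiv:2312.13335.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles. Comm. Math. Phys. 390 (2022).
\bibitem{BoM} P. Boutaud and P. Maillard, A revisited proof of the Seneta--Heyde norming for branching random walks under optimal assumptions. Electron. J. Probab. 24 (2019).
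\bibitem{CFG} Y. Cai, X. Fang and F. Guo, Critical characteristic-polynomial chaos for complex iid matrices. arXiv:2611.01794.
\bibitem{CMNN} R. Chhaibi, P.-L. M\'eliot, J. Najnudel and A. Nikeghbali, Fisher--Hartwig asymptotics and critical moments for the circular beta ensemble. arXiv:2611.02205.
\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert and C. Webb, How much can the eigenvalues of a random Hermitian matrix fluctuate? Duke Math. J. 170 (2021).
\bibitem{DM} L. Dumaz and M. Malvy, Long-range correlation of the Sine$_\beta$ point process. arXiv:2603.15289.
\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Renormalization of critical Gaussian multiplicative chaos and KPZ relation. Comm. Math. Phys. 330 (2014).
\bibitem{FF} P. J. Forrester and N. E. Frankel, Applications and generalizations of Fisher--Hartwig asymptotics. J. Math. Phys. 45 (2004).
\bibitem{Joh} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices. Duke Math. J. 91 (1998).
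\bibitem{JSW} J. Junnila, E. Saksman and C. Webb, Decompositions of log-correlated fields with applications. Ann. Appl. Probab. 29 (2019).
\bibitem{Kah} J.-P. Kahane, Sur le chaos multiplicatif. Ann. Sci. Math. Qu\'ebec 9 (1985).
\bibitem{Kel} A. Keles, Non-intersecting Brownian motions and Gaussian multiplicative chaos. arXiv:2508.11505.
\bibitem{KS} R. Killip and M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles. Duke Math. J. 146 (2009).
\bibitem{Kiv} P. Kivimae, Gaussian multiplicative chaos for Gaussian orthogonal and symplectic ensembles. arXiv:2012.09969.
\bibitem{LLW} G. Lambert, M. Ledoux and C. Webb, Quantitative normal approximation of linear statistics of $\beta$-ensembles. Ann. Probab. 47 (2019).
\bibitem{LN} G. Lambert and J. Najnudel, Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E. arXiv:2407.19817.
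\bibitem{LNPZ} G. Lambert, J. Najnudel, E. Paquette and O. Zeitouni, The mass of the critical C$\beta$E chaos. arXiv:2611.38764.
\bibitem{LOS} G. Lambert, D. Ostrovsky and N. Simm, Subcritical multiplicative chaos for regularized counting statistics from random matrix theory. Comm. Math. Phys. 360 (2018).
\bibitem{HP} Loop equations characterize the Hua--Pickrell, Sine and Airy processes for all $\beta>0$. Preprint, arXiv:2612.46321.
\bibitem{Mal} B. Mallein, Maximal displacement in a branching random walk through interfaces. arXiv:1305.6201.
\bibitem{Nak} F. Nakano, Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble. J. Stat. Phys. 156 (2014).
\bibitem{NSW} M. Nikula, E. Saksman and C. Webb, Multiplicative chaos and the characteristic polynomial of the CUE: the $L^1$-phase. Trans. Amer. Math. Soc. 373 (2020).
\bibitem{Pf} C.-E. Pfister, On the symmetry of the Gibbs states in two dimensional lattice systems. Comm. Math. Phys. 79 (1981).
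\bibitem{Shc} M. Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality. J. Math. Phys. 55 (2014).
\bibitem{SF} B.-J. Shen and P. J. Forrester, Moments of characteristic polynomials for classical $\beta$ ensembles. arXiv:2502.07142.
\bibitem{VV} B. Valk\'o and B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel. Invent. Math. 177 (2009).
\bibitem{Webb} C. Webb, The characteristic polynomial of a random unitary matrix and Gaussian multiplicative chaos -- the $L^2$-phase. Electron. J. Probab. 20 (2015).
\end{thebibliography}

\end{document}
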